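\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=16cm,textheight=22cm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\exc}{\operatorname{ex}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}

\title{Linear connectivity bounds for highly linked orientations of graphs}
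\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garamv\"olgyi, Jord\'an, Kir\'aly and Vill\'anyi [{\bf Forum Math. Pi}
\textbf{13} (2025), Paper No.~e11] confirmed a conjecture of Thomassen by
showing that connectivity $320k^2$ forces a $k$-connected orientation. Bai,
Bang-Jensen and Yan [arXiv:2609.24463] lowered the bound to $(8+o(1))k^2$.
We obtain a much stronger conclusion from a linear hypothesis: there is an
absolute constant $C$ such that every $Ck$-connected graph has a
\emph{$k$-linked} orientation. In this one orientation, any $k$ disjoint
ordered pairs of vertices can be joined by vertex-disjoint directed paths.
The bound is best possible up to the value of $C$.

The theorem cannot be deduced from the connectivity of an orientation,
because digraphs of arbitrarily high connectivity need not be even
$2$-linked. It implies that Thomassen's orientation function is linear. It
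also gives an orientation that contains a subdivision of every small digraph
with arbitrarily prescribed branch vertices.
\end{abstract}

\section{Introduction}

Nash-Williams \cite{NashWilliams} proved that every $2k$-edge-connected graph
has a $k$-arc-connected orientation. By the branching theorem of Edmonds
\cite{Edmonds}, such an orientation has a further property: any $k$
prescribed ordered pairs of vertices can be joined by arc-disjoint directed
paths. We study the corresponding statements for vertex-disjoint paths.

The vertex analogue of the first statement was proposed by Thomassen
\cite{Thomassen1989}.

\begin{conjecture}\label{conj:thomassen}
For each positive integer $q$, all graphs of sufficiently high connectivity
have a $q$-connected orientation.
\end{conjecture}

Write $f(q)$ for the least connectivity that suffices. Jackson and Thomassen
\cite{Thomassen1989} predicted that $f(q)=2q$. This holds for $q=1$ by
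Robbins' theorem \cite{Robbins}, and for $q=2$ by a theorem of Thomassen
\cite{Thomassen2015}. Garamv\"olgyi, Jord\'an, Kir\'aly and Vill\'anyi
\cite{GJKV} settled Conjecture~\ref{conj:thomassen} with $f(q)\le320q^2$, by
packing rigid spanning subgraphs. Bai, Bang-Jensen and Yan \cite{BBY} found
the sharp connectivity threshold for such packings. They combined it with an
undirected linkage among the unused edges to prove $f(q)\le(8+o(1))q^2$.

The vertex analogue of the second statement concerns linkages. A graph or
digraph is {\bf $k$-linked} if it has at least $2k$ vertices and, for all
distinct vertices $s_1,\ldots,s_k,t_1,\ldots,t_k$, it contains
vertex-disjoint paths $P_1,\ldots,P_k$ such that $P_i$ goes from $s_i$ to
$t_i$. Bollob\'as and Thomason \cite{BollobasThomason} showed that
$22k$-connected graphs are $k$-linked, and Thomas and Wollan
\cite{ThomasWollan} reduced the bound to $10k$. Digraphs behave differently.
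Thomassen \cite{Thomassen1991} constructed digraphs of arbitrarily high
connectivity that are not $2$-linked. Positive results therefore need extra
structure, as in the theorem of Pokrovskiy \cite{Pokrovskiy} on tournaments.

In particular, bounds on $f$ give no information about linked orientations.
We know of no earlier result showing that some fixed connectivity forces a
$2$-linked orientation. Our main theorem shows that linear connectivity is
enough for every $k$.

\begin{theorem}\label{thm:main}
There is a positive integer $C$ such that, for every positive integer $k$,
every $Ck$-connected graph has a $k$-linked orientation.
\end{theorem}

Let $g(k)$ be the least integer such that every $g(k)$-connected graph has a
$k$-linked orientation. Theorem~\ref{thm:main} determines the order of
growth of both $g$ and $f$.

\begin{corollary}\label{cor:linear}
For all positive integers $k$ and $q$, the following statements hold.
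\begin{enumerate}[label=\textup{(\alph*)}]
\item $4k-2\le g(k)\le Ck$.
\item $2q\le f(q)\le Cq$.
\end{enumerate}
\end{corollary}

Part~(b) replaces the quadratic bounds of \cite{GJKV,BBY} by a bound of the
order predicted by Jackson and Thomassen. Our constant is very large, and we
do not prove that $f(q)=2q$.

The orientation in Theorem~\ref{thm:main} is chosen before the pairs are
known. This gives a universal orientation for rooted subdivisions.

\begin{corollary}\label{cor:subdivision}
Every $2Ck$-connected graph has an orientation $D$ with the following
property. If $F$ is a digraph with at most $k$ vertices and arcs in total,
and $\varphi:V(F)\to V(D)$ is injective, then $D$ contains a subdivision of
$F$ in which each vertex $v$ of $F$ is represented by $\varphi(v)$.
\end{corollary}

The proof of Theorem~\ref{thm:main} has a local part and a global part. In
the local part we show that a graph with $\Omega(k)$ edges per vertex has a
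subgraph with a $k$-linked orientation, and we prove a companion result for
hypergraphs. Both rest on the fact that digraphs with polynomial vertex
expansion are highly linked. When most edges meet vertices of very large
degree, we use the rigidity packing theorem of \cite{BBY} to pass to a
smaller graph of much higher connectivity. In the global part we replace
linked sets by complete digraphs and merge these sets until only one is
left. A merger needs no more linkedness in its pieces than it delivers, so
the constant does not deteriorate during this process.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects notation and known results, and
Section~\ref{sec:expansion} develops the expansion tools.
Section~\ref{sec:dense} treats dense graphs and hypergraphs.
Theorem~\ref{thm:main} and its corollaries are proved in
Section~\ref{sec:proof}, and Section~\ref{sec:remarks} contains concluding
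remarks.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Graphs are finite and simple. Multigraphs may have parallel edges but no
loops. The {\bf density} of a multigraph $H$ is $|E(H)|/|V(H)|$. We write
$e(X)$ for the number of edges inside $X$, and $e(X,Y)$ for the number of
edges between disjoint sets $X$ and $Y$. A graph or digraph is
{\bf $q$-connected} if it has more than $q$ vertices and stays connected,
respectively strongly connected, when fewer than $q$ vertices are deleted.
Paths in digraphs are directed, and a {\bf digon} is a pair of opposite
arcs. A {\bf separation} of a digraph is a partition $(X,S,Y)$ of its vertex
set such that $X$ and $Y$ are nonempty and no arc goes from $X$ to $Y$.

\subsection{Linkages}

A {\bf linkage} for a family of ordered pairs is a family of vertex-disjoint
paths joining these pairs. We use the next lemma without further mention.

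\begin{lemma}\label{lem:basic}
Let $D$ be a $k$-linked digraph.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Any family of at most $k$ pairwise disjoint pairs $(s_i,t_i)$, where
$s_i=t_i$ is allowed, has a linkage. Thus $j\le k$ disjoint pairs can be
linked while avoiding any $k-j$ other vertices.
\item $D$ is $(2k-1)$-connected. In particular, all in-degrees and
out-degrees are at least $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use additional vertices to complete the family to $k$ pairs of
distinct vertices, and discard what is not needed. For (ii), group the at
most $2k-2$ deleted vertices into at most $k-1$ pairs and apply (i).
\end{proof}

\subsection{Rigidity and matroids}

A graph is {\bf $p$-rigid} if its edges span the generic $p$-dimensional
rigidity matroid of the complete graph on the same vertex set. We need only
the standard fact that a $p$-rigid graph on more than $p$ vertices is
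$p$-connected (see \cite{GJKV}), and the following theorem of Bai,
Bang-Jensen and Yan \cite{BBY}. The earlier bound $10tp(p+1)$ of \cite{GJKV}
would serve equally well.

\begin{theorem}\label{thm:packing}
For all $p\ge2$ and $t\ge1$, every $tp(p+1)$-connected graph has $t$
edge-disjoint $p$-rigid spanning subgraphs.
\end{theorem}

We use Rado's theorem \cite{Rado} in its deficiency form, which is a special
case of the matroid intersection theorem.

\begin{theorem}\label{thm:rado}
Colour the elements of a matroid. Suppose that, for every $q$, deleting any
$q$ colour classes lowers the rank by at most $q$. Then some base has no two
elements of the same colour.
\end{theorem}

\subsection{Partitions and concentration}

Marcus, Spielman and Srivastava \cite[Corollary~1.5]{MSS} proved the
following result.

\begin{theorem}\label{thm:MSS}
Let $w_1,\ldots,w_m$ be vectors in a finite-dimensional Euclidean space with
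$\sum_iw_iw_i^{T}=I$ and $\|w_i\|^2\le\varepsilon$ for all $i$. Then the
indices can be partitioned into two sets $J_1,J_2$ such that
$\|\sum_{i\in J_l}w_iw_i^{T}\|\le(1/\sqrt2+\sqrt\varepsilon)^2$ for $l=1,2$.
\end{theorem}

We also use Chernoff's bound: a sum of independent indicator variables with
mean at least $\mu$ is at most $\mu/2$ with probability at most
$e^{-\mu/8}$.

\section{Expansion and linkages}\label{sec:expansion}

In this section we show that expanding digraphs are highly linked, and we
explain how to find and orient expanders.

\subsection{Expanding digraphs}

For $a>0$ and $x\ge0$, put
\[
\psi_a(x)=a^{1/3}\max\{x,a\}^{2/3}.
\]
This function of $x$ is nondecreasing and subadditive, and
\begin{equation}\label{eq:psi}
a\le\psi_a(x)\le\max\{x,a\},\qquad
\beta\psi_a(x)\ge\psi_{\beta^3a}(x)\quad(0<\beta\le1).
\end{equation}
A digraph is {\bf $a$-expanding} if it has more than $a$ vertices and every
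separation $(X,S,Y)$ satisfies $|S|\ge\psi_a(\min\{|X|,|Y|\})$.

The proof of the next lemma uses the duality between extremal length and
random paths, which goes back to Duffin \cite{Duffin}. Its last step is the
argument of Wanless and Wood \cite{WanlessWood} for independent
transversals.

\begin{lemma}\label{lem:linked}
If $a\ge4\cdot10^4k$, then every $a$-expanding digraph $D$ is $k$-linked.
\end{lemma}

\begin{proof}
Fix distinct vertices $s_1,\ldots,s_k,t_1,\ldots,t_k$. Let $D_i$ be obtained
from $D$ by deleting all of them except $s_i$ and $t_i$. Let $(X,S,Y)$ be a
separation of $D_i$, and put $x=\min\{|X|,|Y|\}$. Then
$|S|\ge\psi_a(x)-2k\ge\psi_a(x)/2$. In particular, $D_i$ is strongly
connected. Moreover,
\begin{equation}\label{eq:S-bound}
|S|\ge\tfrac14\psi_a(x+|S|).
\end{equation}
Indeed, if $|S|\le x$, then $\psi_a(x+|S|)\le2\psi_a(x)$. If $|S|>x$, then
$\psi_a(x+|S|)\le\max\{2|S|,a\}=2|S|$.

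Let $\ell$ be a nonnegative function on $V(D_i)$ with
$\ell(s_i)=\ell(t_i)=0$. Let $\rho(v)$ be the least total $\ell$-weight of a
path from $s_i$ to $v$, counting $v$ itself. We show that
\begin{equation}\label{eq:distance}
\rho(t_i)\le100\,\|\ell\|/\sqrt a,
\end{equation}
where $\|\cdot\|$ is the Euclidean norm. For $0\le\tau<\rho(t_i)$, put
\[
X_\tau=\{v:\rho(v)\le\tau\},\qquad Y_\tau=\{v:\rho(v)-\ell(v)>\tau\},
\]
and let $S_\tau$ be the set of remaining vertices. Then
$(X_\tau,S_\tau,Y_\tau)$ is a separation of $D_i$. Each vertex $v$ lies in
$S_\tau$ for a set of values $\tau$ of measure at most $\ell(v)$.

Put $u_\tau=\min\{|X_\tau\cup S_\tau|,|Y_\tau\cup S_\tau|\}$. Let $I_0$ be
the set of $\tau$ with $u_\tau\le a$. For $j\ge1$, let $I_j$ be the set of
$\tau$ with $2^{j-1}a<u_\tau\le2^ja$. As $\tau$ grows, $X_\tau\cup S_\tau$
increases and $Y_\tau\cup S_\tau$ decreases. Hence the sets $S_\tau$ with
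$\tau\in I_j$ together contain at most $2^{j+1}a$ vertices. Integrating
\eqref{eq:S-bound} over $I_j$ and applying the Cauchy--Schwarz inequality,
we see that the measure $|I_j|$ satisfies
\[
\tfrac14\,2^{2(j-1)/3}a\,|I_j|\le(2^{j+1}a)^{1/2}\|\ell\|.
\]
Thus $|I_j|\le9\cdot2^{-j/6}\|\ell\|/\sqrt a$. Summing over $j$ gives
\eqref{eq:distance}.

Consider the indicator vectors of the interiors of the $s_i$--$t_i$ paths in
$D_i$. Let $z_i$ be the point of least norm in their convex hull. Each of
these vectors has inner product at least $\|z_i\|^2$ with $z_i$. Taking
$\ell=z_i$ in \eqref{eq:distance}, we obtain $\|z_i\|^2\le10^4/a\le1/(4k)$.

Choose independent random paths $P_1,\ldots,P_k$, where $P_i$ is an
$s_i$--$t_i$ path in $D_i$ whose interior contains each vertex $v$ with
probability $z_i(v)$. For $i\ne j$, the paths $P_i$ and $P_j$ meet with
probability at most $\langle z_i,z_j\rangle\le1/(4k)$. Let $\pi(I)$ be the
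probability that the paths indexed by $I$ are pairwise disjoint. We claim
that $\pi(I\cup\{i\})\ge\pi(I)/2$ whenever $i\notin I$. By independence and
induction on $|I|$,
\[
\pi(I)-\pi(I\cup\{i\})
\le\sum_{j\in I}\Pr(P_i\text{ meets }P_j)\,\pi(I\setminus\{j\})
\le k\cdot\frac1{4k}\cdot2\pi(I).
\]
This proves the claim. Hence all $k$ paths are disjoint with positive
probability.
\end{proof}

\subsection{Finding expanders}

From now on, put $\eta=1/100$ and $\gamma=1/400$. The following lemma is a
variant of the density arguments of Mader \cite{Mader} and of Koml\'os and
Szemer\'edi \cite{KomlosSzemeredi}.

\begin{lemma}\label{lem:extract}
Let $\delta>0$ and $a\ge1$. Let $\mu$ be a real function on the subsets of a
nonempty finite set $V$ that vanishes on singletons and satisfies
$\mu(V)\ge\delta|V|$. Then some $U\subseteq V$ with $|U|\ge2$ has the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
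\item $\mu(X)\le\delta|X|$ for every nonempty $X\subsetneq U$, and
$\mu(U)-\mu(U\setminus\{v\})\ge\delta/2$ for every $v\in U$.
\item If $(X,S,Y)$ is a partition of $U$ with $a\le|X|\le|Y|$ and
$|S|\le|X|/2$, then
\[
\mu(U)-\mu(X\cup S)-\mu(Y\cup S)+\delta|S|\ge\gamma\delta a^\eta|X|^{1-\eta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma(x)=2-(a/\max\{x,a\})^\eta$. This is a nondecreasing function
with values in $[1,2)$. Let $U$ be a minimal nonempty set with
$\mu(U)\ge\delta|U|\sigma(|U|)/2$. Then $|U|\ge2$, and (i) follows from
minimality.

For (ii), put $n=|U|$ and $n_1=|X\cup S|$, so that $n_1/n\le3/5$. By
minimality and $\sigma(|Y\cup S|)\le\sigma(n)<2$, the left-hand side is at
least
\[
\frac\delta2\bigl((n_1-|S|)\sigma(n)-n_1\sigma(n_1)\bigr)+\delta|S|
\ge\frac\delta2\,n_1\bigl(\sigma(n)-\sigma(n_1)\bigr)
=\frac\delta2\,a^\eta n_1^{1-\eta}\bigl(1-(n_1/n)^\eta\bigr).
\]
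It remains to note that $1-(3/5)^\eta\ge2\gamma$.
\end{proof}

\subsection{Orientations with balanced cuts}

Polynomial edge expansion makes effective resistances small; compare
\cite{AALO}. We can then split the edges by Theorem~\ref{thm:MSS}, as in the
work of Harvey and Olver \cite{HarveyOlver} on thin trees.

\begin{lemma}\label{lem:balanced}
Let $\delta$ be sufficiently large. Every multigraph of density at least
$\delta$ has a subgraph $H$, on a vertex set $U$, and an orientation of $H$
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H$ has minimum degree at least $\delta/2$. Every nonempty
$X\subseteq U$ with $|X|\le|U|/2$ satisfies $e(X)\le\delta|X|$ and
$e(X,U\setminus X)\ge\gamma\delta|X|^{1-\eta}$.
\item For every $X\subseteq U$, at least $e(X,U\setminus X)/6$ arcs leave
$X$, and at least as many as $e(X,U\setminus X)/6$ arcs enter $X$.
\end{enumerate}
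\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:extract} with $\mu(X)=e(X)$ and $a=1$, and let $H$ be
the subgraph induced by $U$. This gives (i), so $H$ is connected. Put
$n=|U|$.

Let $h:U\to\mathbb R$ take the values $h_1\ge\cdots\ge h_n$, and put
$\mathcal E(h)=\sum_{uv\in E(H)}(h(u)-h(v))^2$. Fix an integer
$1\le x\le n/2$, and put $x'=\min\{2x,\lfloor n/2\rfloor+1\}$ and
$b=\gamma\delta x^{1-\eta}$. Let $T$ consist of the first $x'-1$ vertices in
this order. Let $F$ contain all edges inside $T$, together with the
$\lceil b\rceil$ edges leaving $T$ whose ends in $T$ have the largest values
of $h$. Then $|F|\le3\delta x$.

Every level $\tau\in(h_{x'},h_x)$ is crossed by at least $b$ edges of $H$.
It is also crossed by at least $b$ edges of $F$, because if an edge outside
$F$ crosses it, then so do all the selected edges leaving $T$. Therefore
\[
b(h_x-h_{x'})\le\sum_{uv\in F}|h(u)-h(v)|
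\le\bigl(3\delta x\,\mathcal E(h)\bigr)^{1/2}.
\]
Thus $h_x-h_{x'}\le\sqrt3\,\gamma^{-1}x^{\eta-1/2}(\mathcal E(h)/\delta)^{1/2}$.
Sum this over $x=1,2,4,\ldots$, and do the same for $-h$. We obtain
$(h_1-h_n)^2\le K\mathcal E(h)/\delta$ for an absolute constant $K$. For
large $\delta$, this is at most $\mathcal E(h)/100$.

Let $\Lambda$ be the Laplacian of $H$, acting on the space of vectors with
zero sum. For an edge $uv$, put
$w_{uv}=\Lambda^{-1/2}(\mathbf 1_u-\mathbf 1_v)$. Then
$\sum w_{uv}w_{uv}^T=I$, and
$\|w_{uv}\|^2=\max_h(h(u)-h(v))^2/\mathcal E(h)\le1/100$, where $h$ ranges
over nonconstant functions. Since $(1/\sqrt2+1/10)^2<2/3$,
Theorem~\ref{thm:MSS} partitions $E(H)$ into sets $E_1$ and $E_2$, each
containing at most two thirds of every cut. Hence each contains at least one
third of every cut.

In particular, $(U,E_1)$ is connected. So it has an edge set $J$ whose
vertices of odd degree are exactly those of $H$. All degrees in $H-J$ are
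even, and $H-J$ contains $E_2$. Give $H-J$ an Eulerian orientation and
orient $J$ arbitrarily. This proves (ii).
\end{proof}

\section{Dense graphs and hypergraphs}\label{sec:dense}

Fix a sufficiently large absolute integer $c$, and put $C=c^3$. Every
estimate below that requires $c$ to be large is uniform in all the other
parameters. We prove Theorem~\ref{thm:main} by induction on the number of
vertices. Throughout this section, $n$ is an integer satisfying the
following hypothesis.
\begin{quote}
$(\ast)$ For every $k\ge1$, every $Ck$-connected graph with fewer than $n$
vertices has a $k$-linked orientation.
\end{quote}

\subsection{Dense graphs}

\begin{proposition}\label{prop:graph}
Let $j$ be a positive integer. Every graph with at most $n$ vertices and
density at least $cj$ has a subgraph with a $j$-linked orientation.
\end{proposition}

\begin{proof}
Put $d=cj$, $\theta=d/1000$ and $L=d^{50}$. By passing to a minimal subgraph
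of density at least $d$, we may assume that the graph $G$ has $n_0$ vertices
and exactly $dn_0$ edges, and that every subgraph has density at most $d$.
In the first two cases below we find an $a$-expanding orientation of a
subgraph, where $a/d$ is a positive absolute constant. Since $c$ is large,
Lemma~\ref{lem:linked} then completes the proof.

\medskip\noindent
{\bf Case 1.} \emph{Some subgraph with at most $L$ vertices has density at
least $\theta$.}

Apply Lemma~\ref{lem:extract} to this subgraph with $\mu(X)=e(X)$,
$\delta=\theta$ and $a=\theta/16$. Let $H$ be induced by the resulting set
$U$, so that $H$ has minimum degree at least $\theta/2$. Orient its edges
independently and uniformly at random. With probability at least
$1-2Le^{-\theta/32}$, all in-degrees and out-degrees are at least
$\theta/8$.

Consider a partition $(X,S,Y)$ of $U$ with $a\le x=|X|\le|Y|$ and
$|S|\le(\gamma/2)a^\eta x^{1-\eta}$. Since $x^\eta\le\sqrt d$,
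Lemma~\ref{lem:extract}(ii) gives
\[
e(X,Y)\ge\frac\gamma2\,\theta a^\eta x^{1-\eta}
\ge\frac{\gamma\sqrt d}{2000}\,x.
\]
These edges all receive the same direction with probability $2^{1-e(X,Y)}$.
There are at most $L^{2x}$ such partitions for each $x$. As $d$ is large,
some orientation satisfies the degree bound and has arcs in both directions
between $X$ and $Y$ for all these partitions.

Let $(X,S,Y)$ be a separation of this orientation, and put
$x=\min\{|X|,|Y|\}$. If $x\ge a$, then
$|S|\ge(\gamma/2)a^\eta x^{1-\eta}\ge(\gamma/2)\psi_a(x)$. If $x<a$, then
$|S|\ge\theta/8-x\ge a=\psi_a(x)$. By \eqref{eq:psi}, the orientation is
$(\gamma/2)^3a$-expanding.

\medskip
We may now assume that
\begin{equation}\label{eq:sparse}
\text{every subgraph with at most $L$ vertices has density less than $\theta$.}
\end{equation}
Let $B$ be the set of vertices of degree greater than $d^{12}$, and put
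$A=V(G)\setminus B$. Then $|B|\le2n_0/d^{11}\le n_0/20$.

\medskip\noindent
{\bf Case 2.} \emph{$e(A)\ge dn_0/4$.}

Apply Lemma~\ref{lem:balanced} to $G[A]$ with $\delta=d/4$. The resulting
oriented graph has all in-degrees and out-degrees at least $d/48$. We show
that it is $a$-expanding for $a=d/100$. Let $(X,S,Y)$ be a separation. By
symmetry, we may assume that $x=|X|\le|Y|$.

Suppose that $|X\cup S|\le L$. All arcs with tail in $X$ lie inside
$X\cup S$, so \eqref{eq:sparse} gives $dx/48<\theta(x+|S|)$. Hence
$|S|\ge x$. Also $x+|S|\ge d/48$, and therefore
$|S|\ge\max\{x,a\}\ge\psi_a(x)$.

Suppose that $|X\cup S|>L$. If $|S|\ge x$, then again $|S|\ge\max\{x,a\}$.
Otherwise $x\ge L/2$, so $x^{1-\eta}\ge d^{16}x^{2/3}/2$. Every arc leaving
$X$ ends in $S$, and all degrees are at most $d^{12}$. Thus
\[
|S|\ge\frac{\gamma\delta x^{1-\eta}}{6d^{12}}\ge\psi_a(x).
\]

\medskip\noindent
{\bf Case 3.} \emph{$e(A)<dn_0/4$.}

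Since $e(B)\le d|B|$, we have $e(A,B)\ge dn_0/2$. Put $r=\lfloor d/4\rfloor$,
and let $A'$ be the set of vertices of $A$ with at least $r$ neighbours in
$B$. Then $dn_0/4\le e(A',B)\le d(|A'|+|B|)$, so $|A'|\ge n_0/5$. Put
\[
p=10Cj,\qquad t=\binom r2,\qquad Q=tp(p+1).
\]
Since $p\le10d^3$, we have $Q\le d^9$. Hence $|A'|\ge2Q|B|$.

For each $w\in A'$, fix a set $N_w\subseteq B$ of exactly $r$ neighbours of
$w$. For $U\subseteq B$, let $\nu(U)$ be the number of $w\in A'$ with
$N_w\subseteq U$. Then
\begin{equation}\label{eq:nu}
|U|\le2Q\quad\text{implies}\quad\nu(U)<2Q.
\end{equation}
Otherwise $U$ and $2Q$ of these vertices $w$ would span a subgraph with at
most $4Q\le L$ vertices and density at least $r/2$, contrary to
\eqref{eq:sparse}. In particular, $|B|>2Q$.

Choose a minimal set $U\subseteq B$ with $|U|\ge2Q$ and
$\nu(U)\ge2Q(|U|-Q)$. By \eqref{eq:nu}, $|U|>2Q$. Let $F$ be the graph on
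$U$ formed by the union of the complete graphs on the sets
$N_w\subseteq U$. We claim that $F$ is $Q$-connected. By minimality, every
vertex of $U$ lies in $N_w\subseteq U$ for more than $2Q$ vertices $w$. By
\eqref{eq:nu}, its closed neighbourhood in $F$ has more than $2Q$ vertices.
Suppose that $(X,S,Y)$ is a partition of $U$ with $X,Y$ nonempty, $|S|<Q$,
and no edge of $F$ between $X$ and $Y$. Then $X\cup S$ and $Y\cup S$ both
have more than $2Q$ vertices. Minimality gives
\[
\nu(U)\le\nu(X\cup S)+\nu(Y\cup S)<2Q(|U|+|S|-2Q)<2Q(|U|-Q),
\]
a contradiction. This proves the claim.

By Theorem~\ref{thm:packing}, $F$ has $t$ edge-disjoint $p$-rigid spanning
subgraphs. Colour each edge of $F$ by one vertex $w$ such that
$N_w\subseteq U$ contains both its ends. Each colour is used at most $t$
times. Deleting $q$ colour classes therefore removes at most $q$ edges from
one of the $t$ rigid subgraphs, and so lowers the rank in the rigidity
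matroid by at most $q$. By Theorem~\ref{thm:rado}, $F$ has a $p$-rigid
spanning subgraph whose edges have distinct colours. This subgraph is
$p$-connected and has fewer than $n$ vertices. By $(\ast)$, it has a
$10j$-linked orientation $D_0$.

Replace every arc $uv$ of $D_0$ by the path $u\to w\to v$, where $w$ is its
colour. Orient the other edges between $w$ and $N_w$ so that $w$ has at
least $6j$ in-neighbours and at least $6j$ out-neighbours. We obtain an
orientation $D$ of a subgraph of $G$, and we show that it is $j$-linked.

Let $Z=\{s_1,\ldots,s_j,t_1,\ldots,t_j\}$ consist of $2j$ vertices of $D$.
Let $Z_0$ consist of $Z\cap U$ and the ends of all arcs of $D_0$ whose
colours belong to $Z$. Then $|Z_0|\le4j$. Greedily choose $2j$ distinct
vertices $s_i',t_i'\in U\setminus Z_0$, where $s_i'$ is an out-neighbour of
$s_i$ and $t_i'$ is an in-neighbour of $t_i$. Here neighbours are taken in
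$D_0$ for vertices of $Z\cap U$, and in $D$ for the other vertices of $Z$.
Link the pairs $(s_i',t_i')$ in $D_0-Z_0$, and add the first and last arcs.
Every arc of $D_0$ that we have used has an end outside $Z_0$, so its colour
is not in $Z$. Subdividing these arcs by their colours gives the required
linkage in $D$.
\end{proof}

\subsection{Dense hypergraphs}

Fix a positive integer $k$. A pair $(x,y)$ of nonnegative integers is
{\bf balanced} if
\[
\min\{x,y\}\ge\min\{2k,(x+y)/3\}.
\]
A coordinatewise sum of balanced pairs is balanced.

Hypergraphs may have repeated hyperedges, and we call their vertices
{\bf nodes}. The {\bf excess} of a set $X$ of nodes is
\[
\exc(X)=\sum_e\max\{|e\cap X|-1,0\}.
\]
A {\bf directed subhypergraph} on a node set $U$ consists of some of the
hyperedges, with two disjoint nonempty sets $e^-,e^+\subseteq e\cap U$ for
each chosen hyperedge $e$. Their elements are the {\bf tails} and
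{\bf heads} of $e$, respectively. A {\bf route} from $u$ to $v$ is a
sequence $u=u_0,e_1,u_1,\ldots,e_q,u_q=v$ with distinct hyperedges, such
that $u_{i-1}\in e_i^-$ and $u_i\in e_i^+$ for all $i$. Nodes may be
repeated.

\begin{proposition}\label{prop:hyper}
Consider a hypergraph with a nonempty node set $N$, at most $n$ nodes and
hyperedges in total, and $\exc(N)\ge40ck|N|$. It has a directed
subhypergraph on a set $U$ with $|U|\ge2$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The pair $(|e^-|,|e^+|)$ is balanced for each of its hyperedges $e$.
\item Let $Z$ be a set of at most $6k$ hyperedges. Any list of at most $k$
ordered pairs of nodes of $U$, with repetitions allowed, can be joined by
routes that avoid $Z$ and pairwise share no hyperedge.
\end{enumerate}
\end{proposition}

\begin{proof}
The {\bf line digraph} of a directed subhypergraph has the hyperedges as
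vertices, with an arc from $e$ to $e'$ when a head of $e$ is a tail of $e'$.
For (ii), it suffices that the line digraph is $10k$-linked and that every
node of $U$ is a tail of at least $10k$ hyperedges and a head of at least
$10k$ hyperedges. Indeed, we can then choose distinct first and last
hyperedges outside $Z$ for all the routes, and link them while avoiding $Z$.

Put $d=40ck$, $\theta=d/1000$ and $L=d^{50}$. Call a hyperedge large if it
has at least $d/2$ nodes. Suppose that the large hyperedges contribute at
least $d|N|/2$ to $\exc(N)$. Then their bipartite incidence graph with $N$
has density at least $d/4=10ck$. By Proposition~\ref{prop:graph}, it has a
subgraph with a $10k$-linked orientation. Let $U$ be the set of nodes of
this subgraph. Take the in-neighbours of each hyperedge as its tails and the
out-neighbours as its heads. All in-degrees and out-degrees are at least
$10k$, and the line digraph is $10k$-linked. Thus (i) and (ii) hold.

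We may therefore delete the large hyperedges and assume that
$\exc(N)\ge d|N|/2$. In each of two cases we construct a directed
subhypergraph in which every node is a tail, and also a head, of
$\Omega(d)$ hyperedges, and whose line digraph is $\Omega(d)$-expanding. The
implicit constants are absolute. Since $c$ is large,
Lemma~\ref{lem:linked} then gives (ii).

We use the following observation in both cases. Let $(\cX,\cS,\cY)$ be a
separation of the line digraph. The set $X$ of all heads of members of $\cX$
is disjoint from the set of all tails of members of $\cY$. Our constructions
have the same properties after heads and tails are interchanged, so we may
assume that $x=|X|\le|U|/2$. Moreover,
\begin{equation}\label{eq:in-S}
\text{every hyperedge with a tail in $X$ and a head outside $X$ belongs to $\cS$.}
\end{equation}

\medskip\noindent
{\bf Case 1.} \emph{Some nonempty set $N_0$ of at most $L$ nodes has
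$\exc(N_0)\ge\theta|N_0|$.}

Apply Lemma~\ref{lem:extract} to $N_0$ with $\mu=\exc$, $\delta=\theta$ and
$a=1$. Restrict the hyperedges to the resulting set $U$, and keep those that
still have at least two nodes. Let $\partial(X)$ be the number of hyperedges
meeting both $X$ and $U\setminus X$. It equals
$\exc(U)-\exc(X)-\exc(U\setminus X)$. Hence, for $1\le|X|\le|U|/2$,
\[
\exc(X)\le\theta|X|
\qquad\text{and}\qquad
\partial(X)\ge\gamma\theta|X|^{1-\eta}\ge\gamma\theta|X|/\sqrt d.
\]
Independently for each hyperedge $e$, let $e^-$ be a uniformly random subset
of size $\lfloor|e|/2\rfloor$, and put $e^+=e\setminus e^-$. Then (i) holds.
A hyperedge counted by $\partial(X)$ has a tail in $X$ and a head outside
$X$ with probability at least $1/4$. By Chernoff's bound, fewer than
$\partial(X)/8$ hyperedges do so with probability at most
$e^{-\partial(X)/32}$. The same is true in the opposite direction. There are
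at most $L^x$ sets of size $x$, so some choice avoids all these events. In
particular, every node is a tail, and also a head, of at least
$\gamma\theta/8$ hyperedges.

For a separation as above, \eqref{eq:in-S} gives $|\cS|\ge\partial(X)/8$.
Every member of $\cX$ meets $X$, so $|\cX|\le\theta x+\partial(X)$. Since
$\partial(X)\ge\gamma\theta x^{2/3}\ge\gamma\theta$,
\[
\psi_\theta(|\cX|)\le\theta x^{2/3}+\max\{\partial(X),\theta\}
\le2\partial(X)/\gamma\le16|\cS|/\gamma.
\]
Thus the line digraph is $(\gamma/16)^3\theta$-expanding.

\medskip\noindent
{\bf Case 2.} \emph{Every nonempty set $X$ of at most $L$ nodes has
$\exc(X)<\theta|X|$.}

Choose $\lfloor|e|/2\rfloor$ disjoint pairs of nodes in each hyperedge $e$.
These pairs form a multigraph on $N$ of density at least $\delta=d/4$. Let
$H$ be the oriented subgraph, on a set $U$, given by
Lemma~\ref{lem:balanced}. Keep the hyperedges that supply at least one arc
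of $H$. Let $e^-$ and $e^+$ be the sets of tails and heads of the arcs
supplied by $e$. Then $|e^-|=|e^+|$, and every node of $U$ is a tail, and
also a head, of at least $\delta/12$ hyperedges.

Consider a separation as above. Suppose first that $x\le L$. Let
$s\ge\delta x/2$ be the sum of the degrees in $H$ of the nodes of $X$. Then
$|\cX|\le s$, and at least $s/6$ arcs have their tail in $X$. At most
$2\exc(X)\le2\theta x\le s/12$ of these arcs come from hyperedges that meet
$X$ in two or more nodes. The others come from distinct hyperedges, which
belong to $\cS$ by \eqref{eq:in-S}. Hence
\[
|\cS|\ge s/12\ge\psi_{\delta/2}(|\cX|)/12.
\]

Suppose next that $x>L$, and put
$b=e(X,U\setminus X)\ge\gamma\delta x^{1-\eta}$. Each hyperedge supplies
fewer than $d$ arcs, so $|\cS|\ge b/(6d)$. Also $|\cX|\le\delta x+b$. Since
$x>d^{50}$ and $d$ is large,
\[
\psi_\delta(|\cX|)\le\delta x^{2/3}+\delta^{1/3}b^{2/3}
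\le\frac b{12d}+\frac b{12d}\le|\cS|.
\]
Thus the line digraph is $\delta/(2\cdot12^3)$-expanding.
\end{proof}

\section{Highly linked orientations}\label{sec:proof}

We now build linked sets with Proposition~\ref{prop:graph} and merge them
with Proposition~\ref{prop:hyper}. A merger may route paths through vertices
outside the merged set, and it then fixes the directions of some edges at
these vertices. The main task is to keep track of these edges, so that
further mergers remain possible.

\subsection{Completing a linked set}

In a {\bf mixed graph} $M$, each pair of vertices is joined by an undirected
edge, a single arc, a digon, or nothing. An orientation of $M$ directs the
undirected edges and keeps all arcs and digons. For $W\subseteq V(M)$, let
$M^W$ be obtained by joining every two vertices of $W$ by a digon, in place
of whatever joined them before.

A linkage is {\bf shortest} if it has the fewest vertices among all linkages
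for the same pairs. In an orientation of $M^W$, each path of a shortest
linkage meets $W$ in at most two vertices. If it meets $W$ in two vertices,
then they are consecutive on the path.

\begin{lemma}\label{lem:complete}
If both $M[W]$ and $M^W$ have $k$-linked orientations, then so does $M$.
\end{lemma}

\begin{proof}
Orient the edges inside $W$ as in the orientation of $M[W]$, and all other
edges as in the orientation of $M^W$. Given $k$ pairs, take a shortest
linkage in the orientation of $M^W$. Its paths meet $W$ in at most $k$
disjoint pairs or single vertices. Join these by a linkage in the
orientation of $M[W]$.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{thm:main}}{Proof of the main theorem}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be a $Ck$-connected graph with vertex set $V$, and put $n=|V|$. By
induction, $(\ast)$ holds. Put
\[
h=64\cdot40ck\qquad\text{and}\qquad b=64h.
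\]
Since $C=c^3$ and $c$ is large, we have $Ck\ge20cb$.

Let $M$ be a mixed graph obtained from $G$ by orienting some edges and
placing digons on some pairs of vertices. An edge of $G$ is {\bf fixed} if
it is a single arc in $M$, and {\bf open} otherwise. Let $\cB$ be a family
of disjoint subsets of $V$, called {\bf blocks}. The vertices in no block
are {\bf free}, and $R$ denotes the set of free vertices. An {\bf anchor}
from a vertex $z$ to a block $P$ not containing $z$ is a path $u\to z\to u'$
in $M$ with distinct $u,u'\in P$. Its {\bf apex} is $z$, and its {\bf feet}
are $u$ and $u'$.

A {\bf configuration} is a triple $(M,\cB,\cL)$, where $\cL$ is a set of
anchors, that satisfies the following conditions. From now on, only members
of $\cL$ are called anchors.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item If $M$ has a $k$-linked orientation, then so does $G$.
\item Every block has at least $b$ vertices, and any two of its vertices are
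joined by a digon. No digon meets $R$.
\item No vertex is a foot of two anchors. For each vertex $z$ and block $P$,
there is at most one anchor from $z$ to $P$.
\item Every fixed edge can be written as $zu$, where $u$ lies in a block $P$
and there is an anchor from $z$ to $P$.
\item For each free vertex $z$ and block $P$, the numbers of fixed edges
directed from $P$ to $z$ and from $z$ to $P$ form a balanced pair.
\end{enumerate}
Whenever we enlarge or merge blocks below, we discard each anchor whose apex
and feet now lie in the same block. Among anchors that now have the same
apex and the same block, we keep just one. This maintains (C3) and (C4).

The triple $(G,\varnothing,\varnothing)$ is a configuration. Choose a
configuration with $|R|$ minimum and, subject to this, with $m=|\cB|$
minimum. If $V$ is a block, then $M$ is a complete digraph and we are done
by (C1). Suppose, for a contradiction, that $V$ is not a block.

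\begin{claim}\label{clm:absorb}
A free vertex has fewer than $10k$ neighbours in each block.
\end{claim}

\begin{proof}
Suppose that a free vertex $z$ has at least $10k$ neighbours in a block $P$.
Then at least $4k$ of the edges between $z$ and $P$ are open, or at least
$6k$ are fixed. By (C5), in both cases we can arrange that $z$ has $2k$
in-neighbours and $2k$ out-neighbours in $P$. Since $P$ is complete, $M[W]$
has a $k$-linked orientation for $W=P\cup\{z\}$. Replace $M$ by $M^W$ and
$P$ by $W$. By Lemma~\ref{lem:complete}, this gives a configuration with
fewer free vertices.
\end{proof}

\begin{claim}\label{clm:sparse}
Let $H$ be a subgraph of $G$ in which every edge is open and has an end in
$R$. Then $H$ has density less than $cb$.
\end{claim}

\begin{proof}
Otherwise Proposition~\ref{prop:graph} gives a subgraph of $H$, on a set
$W$, with a $b$-linked orientation. We have $|W\cap R|\ge b$. This is clear
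if $W\subseteq R$. If not, a vertex of $W\setminus R$ has at least $b$
neighbours in this subgraph, and they all lie in $R$. Replace $M$ by $M^W$
and add $W\cap R$ as a new block. By Lemma~\ref{lem:complete}, this gives a
configuration with fewer free vertices.
\end{proof}

In particular, $m\ge1$, since $G$ has density at least $Ck/2$.

A {\bf connector} from a vertex $z$ to a block $P$ not containing $z$ is
either an anchor from $z$ to $P$, or an open edge $zu$ with $u\in P$. In the
second case, $z$ is its apex and $u$ is its only foot. A {\bf system} is a
set of connectors satisfying the following conditions.
\begin{itemize}
\item No two of them share a foot, and no two have both the same apex and
the same block.
\item Either they are all anchors, or they are all open edges whose feet are
not feet of anchors.
\end{itemize}
For an apex $z$ of a system, let $e_z$ be the set of blocks to which the
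system connects $z$, together with the block containing $z$ if there is one.
The {\bf excess} of the system is $\sum_z(|e_z|-1)$.

\begin{claim}\label{clm:merge}
Every system has excess less than $hm$.
\end{claim}

\begin{proof}
Suppose that a system has excess at least $hm$. We first separate its apexes
from its feet. Colour the vertices red or blue, independently and uniformly
at random, and keep the connectors with a red apex and blue feet. Given that
$z$ is red, the members of $e_z$ survive independently, each with
probability at least $1/4$. Consider $\lfloor|e_z|/2\rfloor$ disjoint pairs
in $e_z$. The new contribution of $z$ to the excess is at least the number
of surviving pairs, so its expectation is at least $(|e_z|-1)/64$.

Hence there is a system of excess at least $40ckm$ in which no apex is a
foot. Discard the apexes with $|e_z|=1$. Each remaining apex has a foot of
its own, so there are at most $n/2$ of them. Also $m\le n/2$. Apply
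Proposition~\ref{prop:hyper} to the hypergraph with node set $\cB$ and
hyperedges $e_z$. We obtain a set $U$ of at least two blocks, a set $A$ of
apexes, and sets $e_z^-,e_z^+\subseteq U$ for $z\in A$. Let $W$ be the union
of the blocks in $U$.

Call the connector from $z\in A$ to $P$ \emph{incoming} if $P\in e_z^-$, and
\emph{outgoing} if $P\in e_z^+$. Call it \emph{used} in either case. Direct
each used undirected edge towards its apex if it is incoming, and away from
its apex if it is outgoing. Let $M_1$ be the resulting mixed graph. Anchors
and digons already provide both directions. So in $M_1$ every incoming
connector gives an arc from a foot to its apex, and every outgoing connector
gives an arc from its apex to a foot. All these feet lie in $W$. Each
$z\in A\setminus W$ has both an incoming and an outgoing connector.

Replace $M$ by $M_1^W$, and replace the blocks in $U$ by the single block
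$W$. If the system consists of open edges, then for each $z\in A\setminus W$
add an anchor from $z$ to $W$, formed by one incoming and one outgoing
connector. We show that this gives a configuration, contrary to the
minimality of $m$.

Condition (C2) is clear. The feet of the new anchors are distinct and are
not feet of old anchors, so (C3) holds. Every newly fixed edge joins a
vertex of $A\setminus W$ to $W$, so (C4) holds. If $z\in A$ is free and the
system consists of open edges, then no used connector at $z$ is a digon.
The newly fixed edges at $z$ are therefore counted by the balanced pair
$(|e_z^-|,|e_z^+|)$. Since sums of balanced pairs are balanced, (C5) holds.

It remains to prove (C1). Let $D'$ be a $k$-linked orientation of $M_1^W$.
Let $D$ be an orientation of $M_1$ that agrees with $D'$ on all edges not
inside $W$. Since $D$ is also an orientation of $M$, it suffices to show
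that $D$ is $k$-linked.

Given $k$ pairs, take a shortest linkage for them in $D'$, and let $T$ be
its vertex set. Then $|T\cap W|\le2k$. Let $Z$ be the set of $z\in A$ such
that $T$ contains $z$ or a foot of a used connector at $z$. We claim that
$|Z|\le6k$. Every vertex of $T\cap W$ accounts for at most one member of
$Z$. Each remaining member of $Z$ lies in $T\setminus W$, and the feet of
its used connectors lie outside $T$. Suppose that five such members lie on
one path of the linkage. Let $z$ be the first and $z'$ the last. Let $u$ be
the foot reached from $z$ by an outgoing connector, and let $u'$ be the foot
that reaches $z'$ by an incoming connector. We can replace the subpath from
$z$ to $z'$ by $z\to u\to u'\to z'$, which gives a shorter linkage. Hence
each path contains at most four such members, and $|Z|\le2k+4k$.

The linkage uses at most $k$ arcs $x_iy_i$ inside $W$, and all its other
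arcs belong to $D$. By Proposition~\ref{prop:hyper}(ii), there are routes
from the old block containing $x_i$ to the old block containing $y_i$ that
share no hyperedge and avoid all $e_z$ with $z\in Z$. Consider a step
$P,e_z,P'$ of one of these routes. It gives a path in $D$ from $P$ to $P'$
through $z$, as follows. The path starts at $z$ if $z\in P$, and otherwise
reaches $z$ along the incoming connector from $P$. It ends at $z$ if
$z\in P'$, and otherwise continues along the outgoing connector to $P'$.

These short paths are pairwise disjoint, because connectors have distinct
feet and no apex is a foot. They avoid $T$ by the definition of $Z$. Since
the old blocks are complete in $D$, the short paths of the $i$th route can
be joined by single arcs into a path from $x_i$ to $y_i$. Replacing each arc
$x_iy_i$ by this path gives the required linkage in $D$.
\end{proof}

The anchors form a system. A free apex contributes one less than its number
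of anchors to the excess, and any other apex contributes its number of
anchors. Claim~\ref{clm:merge} therefore shows that fewer than $hm$ free
vertices are apexes of two or more anchors, and that
\begin{equation}\label{eq:anchors}
|\cL|<|R|+hm.
\end{equation}

\begin{claim}\label{clm:few}
$|R|\le10hm$.
\end{claim}

\begin{proof}
Suppose that $hm<|R|/10$. Take a maximal family of disjoint triples
$\{z,u,u'\}$ such that $z$ is free, $u$ and $u'$ lie in different blocks and
are not feet of anchors, and $zu$ and $zu'$ are open edges. These edges form
a system whose excess is the number of triples. So there are fewer than $hm$
triples.

Let $Y$ be the set of free vertices that lie in no triple and are apexes of
at most one anchor. Then $|Y|\ge4|R|/5$. Let $X$ consist of $R$, the feet of
all anchors, and the vertices of all triples. By \eqref{eq:anchors},
$|X|\le4|R|$.

Let $z\in Y$. By (C4), all fixed edges at $z$ go to one block. By the
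maximality of the family of triples, all open edges from $z$ to
$V\setminus X$ go to one block. Claim~\ref{clm:absorb} now shows that at
least $Ck-20k\ge Ck/2$ open edges join $z$ to $X$. Thus $X$ spans at least
$Ck|Y|/4\ge Ck|R|/5$ open edges with an end in $R$. They form a subgraph of
density at least $Ck/20\ge cb$, contrary to Claim~\ref{clm:sparse}.
\end{proof}

By \eqref{eq:anchors} and Claim~\ref{clm:few}, we have $|\cL|<11hm$. We
finish by constructing a system of large excess.

Every block $P$ satisfies $|V\setminus P|\ge b$. This is clear if $m\ge2$.
If $m=1$, then there is a free vertex, and by Claim~\ref{clm:absorb} it has
at least $Ck-10k\ge b$ neighbours outside $P$. Since $|P|\ge b$ and $G$ is
$b$-connected, fewer than $b$ vertices cannot cover all edges leaving $P$.
By K\"onig's theorem, $G$ has a matching of size $b$ between $P$ and
$V\setminus P$. Fix one such matching for each block.

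Consider the $bm$ ordered pairs $(u,z)$ such that $u$ lies in a block $P$
and $uz$ belongs to the matching chosen for $P$. A pair is determined by
$u$, and also by $P$ and $z$. Discard the pairs in which $u$ is a foot of an
anchor; there are at most $2|\cL|$ of them. Discard also the pairs in which
$uz$ is fixed. For such a pair, (C4) gives an anchor from $z$ to $P$ or an
anchor with apex $u$. Each anchor arises at most once in each of these two
ways, so we discard at most $2|\cL|$ further pairs.

The remaining pairs, regarded as connectors with apex $z$ and foot $u$, form
a system. Its excess is at least
\[
bm-4|\cL|-|R|\ge(64-44-10)hm>hm.
\]
This contradicts Claim~\ref{clm:merge} and completes the proof.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
The upper bounds follow from Theorem~\ref{thm:main} and
Lemma~\ref{lem:basic}(ii). A graph with a $q$-connected orientation has
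minimum degree at least $2q$. So the $(2q-1)$-connected graph $K_{2q}$ has
no such orientation, and $f(q)\ge2q$. Finally, Lemma~\ref{lem:basic}(ii)
gives $g(k)\ge f(2k-1)\ge4k-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subdivision}]
Let $D$ be a $2k$-linked orientation. Its in-degrees and out-degrees are at
least $2k$. For every arc $uv$ of $F$, choose an out-neighbour of
$\varphi(u)$ and an in-neighbour of $\varphi(v)$, so that all chosen
vertices are distinct and lie outside $\varphi(V(F))$. Link the chosen pairs
while avoiding $\varphi(V(F))$, and add the first and last arcs.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We have not tried to optimize $C$. For moderate values of $q$, the explicit
quadratic bounds of \cite{BBY} are better than
Corollary~\ref{cor:linear}(b). The conjecture $f(q)=2q$ appears to need
different methods. For linked orientations, we do not know whether the
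degree obstruction in Corollary~\ref{cor:linear}(a) is the only one.

\begin{problem}
Determine $g(k)$. In particular, is $g(k)=(4+o(1))k$?
\end{problem}

Theorems~\ref{thm:main} and~\ref{thm:packing} together give a packing
result. Every $t\,Ck(Ck+1)$-connected graph has an orientation that contains
$t$ arc-disjoint $k$-linked spanning subdigraphs. Indeed, the graph has $t$
edge-disjoint $Ck$-rigid spanning subgraphs, and each of them is
$Ck$-connected.

Jackson and Thomassen \cite{Thomassen1989} also conjectured that every
$2k$-connected digraph has a $k$-connected spanning subdigraph without
digons. Theorem~\ref{thm:main} has no analogue in this setting. The digraphs
of \cite{Thomassen1991} have arbitrarily high connectivity, yet none of
their spanning subdigraphs is $2$-linked. Thus the freedom to choose the
direction of every edge is essential for our result.

\end{document}
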